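\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}\def\E{\mathbb{E}}\def\one{\mathbf{1}}
\def\F{\mathcal{F}}\def\G{\mathcal{G}}\def\cH{\mathcal{H}}\def\K{\mathcal{K}}\def\T{\mathcal{T}}
\def\eps{\epsilon}\def\lam{\lambda}\def\om{\omega}\def\p{\partial}
\def\la{\langle}\def\ra{\rangle}\def\ls{\lesssim}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\be{\begin{equation}}\def\ee{\end{equation}}

\begin{document}
\title{Derivation of the linearized kinetic equation for Rossby waves at all kinetic times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
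We consider the Euler equation on the $\beta$-plane with a smooth frequency cutoff $\chi$,
\[
\p_t q+\p_{x_1}\Delta^{-1}q+\eps\,\chi(D)\{\Delta^{-1}\chi(D)q,\ \chi(D)q\}=0,
\]
on a large two-dimensional torus, with data distributed by the energy--enstrophy Gibbs measure. We let the torus grow and then let $\eps\to0$. On the time scale $\eps^{-2}$, and for arbitrarily large kinetic times, the fluctuations of the spectrum converge to the Gaussian process governed by the linearized Rossby wave kinetic equation. Each Fourier mode decorrelates exponentially at the golden rule rate. The equation contains neither noise nor dissipation. The proof rests on an a priori smoothing estimate for the resolvent of the nonlinear flow, and on a compactness argument that rules out recollisions. No Feynman diagram has to be estimated.
\end{abstract}

{\small\noindent 2020 Mathematics Subject Classification. 35Q86; 35Q82; 76F55; 82C05.\\
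Key words and phrases. Rossby waves; Wave kinetic equation; Equilibrium fluctuations; Wiener chaos.}

\tableofcontents

\section{Introduction}
\subsection{Literature review and main results}
Consider the barotropic vorticity equation on the torus $(\R/2\pi L\mathbb{Z})^2$:
\be\label{beta}
\p_t q+\p_{x_1}\Delta^{-1}q+\eps\,\chi(D)\{\Delta^{-1}\chi(D)q,\ \chi(D)q\}=0,\qquad
q=\frac1L\sum_{k\in\mathbb{D}_L}\hat q_k(t)e^{ik\cdot x}.
\ee
Here $q$ is real, $\{f,h\}=\p_{x_1}f\,\p_{x_2}h-\p_{x_2}f\,\p_{x_1}h$, $\mathbb{D}$ is the open unit disc, and $\mathbb{D}_L=\mathbb{D}\cap L^{-1}\mathbb{Z}^2\setminus\{0\}$. The cutoff $\chi\in C_c^\infty(\mathbb{D})$ is real and even, and is otherwise arbitrary. Equation \eqref{beta} is the basic model for planetary (Rossby) waves and for drift waves in plasmas, see \cite{CNQ}. In Fourier variables it reads
\[
\p_t\hat q_k=-i\om(k)\hat q_k+\frac{\eps}{2L}\sum_{l+m=k}T(l,m)\hat q_l\hat q_m,
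\]
where
\[
\om(k)=-\frac{k^{(1)}}{|k|^2},\qquad T(l,m)=\chi(l)\chi(m)\chi(l+m)\,(l\wedge m)\big(|m|^{-2}-|l|^{-2}\big).
\]
For $k_1+k_2+k_3=0$ we write $T_1=T(k_2,k_3)$, $T_2=T(k_3,k_1)$, $T_3=T(k_1,k_2)$, and $\om_j=\om(k_j)$, with the same convention for other functions. Wave turbulence theory predicts that $N=\E|\hat q_k|^2$ evolves in the slow time $\tau=\eps^2t$ by
\be\label{WKE}
\p_\tau N_1=\pi\int\delta(\om_1+\om_2+\om_3)\,T_1\big(T_1N_2N_3+T_2N_3N_1+T_3N_1N_2\big)\,dk_2 .
\ee
This equation goes back to the 1960s \cite{LHG}, and it underlies the weakly nonlinear theory of zonal jets \cite{CNQ}. The question is whether it describes the solutions of \eqref{beta}. We first review what is known for related models.

\textbf{Case 1: Four-wave interactions.} Lukkarinen and Spohn \cite{LS} treated the lattice Schr\"odinger equation in thermal equilibrium in dimension $d\ge4$. They proved exponential decay of the field correlation for short kinetic times. Deng and Hani derived the nonlinear kinetic equation from the cubic Schr\"odinger equation for $d\ge3$, first for short kinetic times \cite{DH1} and then over its whole lifespan \cite{DH2}.

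\textbf{Case 2: Three-wave interactions with noise.} The closest work to ours is by Faou \cite{Fa}. He considered a two-dimensional KP equation with a smooth frequency cutoff, and data that deviate by $O(1/L)$ from an invariant Gaussian measure. He derived the linearized kinetic equation in the presence of a random forcing of the phases, which is removed only after the kinetic limit. Staffilani and Tran \cite{ST} studied the nonlinear kinetic equation for a lattice Zakharov--Kuznetsov equation, again with a phase noise.

\textbf{Case 3: Three-wave interactions without noise.} Ma \cite{Ma} came within an arbitrarily small power of the kinetic time for KdV type equations with $d\ge3$. Brun \cite{Br} treated a quadratic Schr\"odinger equation with well-prepared data. To our knowledge, neither \eqref{WKE} nor its linearization has been derived at a positive kinetic time.

We derive the linearization, without noise and for all kinetic times. Fix $\mu(k)=\mu_0+\mu_1|k|^2$, positive on $\overline{\mathbb{D}}$, and set
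\[
N_*(k)=\frac{|k|^2}{\mu(k)},\qquad z_k=\frac{\hat q_k}{\sqrt{N_*(k)}},\qquad g(l,m)=T(l,m)\sqrt{\frac{N_*(l)N_*(m)}{N_*(l+m)}} .
\]
Under the energy--enstrophy Gibbs measure \cite{SHH}, the $z_k$ are standard complex Gaussians, independent apart from the relation $z_{-k}=\bar z_k$. This measure is invariant, and $N_*$ is a stationary solution of \eqref{WKE}. Substituting $N=N_*(1+h)$ and linearizing gives $\p_\tau h=-\K h$, where
\be\label{K}
(\K h)(k_1)=\pi\int\delta(\om_1+\om_2+\om_3)\,g_1\,(g_1h_1+g_2h_2+g_3h_3)\,dk_2 .
\ee
We understand $\delta$ as the limit of the Poisson kernel. We will see that $\K$ is bounded, self-adjoint and nonnegative on the even functions in $L^2(\mathbb{D})$. The damping rate of one mode, including its frequency shift, is
\be\label{gamma}
\gamma(p)=\frac12\int_0^\infty\!\!\int g(l,p-l)^2e^{it\Omega(l,p-l)}\,dl\,dt,\qquad \Omega(l,m)=\om(l+m)-\om(l)-\om(m).
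\ee
Its real part is the golden rule rate $\frac\pi2\int\delta(\Omega)g^2\,dl\ge0$.

For an even $h\in C(\overline{\mathbb{D}})$, and for $k_L\in\mathbb{D}_L$ with $k_L\to k\in\mathbb{D}\setminus\{0\}$, define
\[
X(\tau,h)=\frac1{\sqrt2\,L}\sum_{l\in\mathbb{D}_L}h(l)\big(|z_l(\tau/\eps^2)|^2-1\big),\qquad
Y(\tau,k)=e^{i\om(k_L)\tau/\eps^2}z_{k_L}(\tau/\eps^2).
\]

\begin{theorem}\label{thm1}
Let the data of \eqref{beta} be distributed by the Gibbs measure. For all real even $f,h\in C(\overline{\mathbb{D}})$, all $k\in\mathbb{D}\setminus\{0\}$ and all $\tau_*<\infty$,
\begin{align*}
&\lim_{\eps\to0}\limsup_{L\to\infty}\sup_{0\le\tau\le\tau_*}\big|\E[X(0,f)X(\tau,h)]-\la f,e^{-\tau\K}h\ra_{L^2}\big|=0,\\
&\lim_{\eps\to0}\limsup_{L\to\infty}\sup_{0\le\tau\le\tau_*}\big|\E[\overline{Y(0,k)}\,Y(\tau,k)]-e^{-\gamma(k)\tau}\big|=0.
\end{align*}
\end{theorem}

\begin{theorem}\label{thm2}
In the same setting, let $S$ be a finite real linear combination of variables $X(\tau,h)$, $\Re Y(\tau,k)$ and $\Im Y(\tau,k)$, with $\tau\ge0$ and $h$ real. Then
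\[
\lim_{\eps\to0}\limsup_{L\to\infty}\big|\E e^{iS}-e^{-\E S^2/2}\big|=0 .
\]
\end{theorem}

Thus the finite-dimensional distributions of $X$ converge to those of the stationary solution of the fluctuating kinetic equation $dX=-\K X\,d\tau+\sqrt{2\K}\,dW$. Each mode converges to a complex Ornstein--Uhlenbeck process. These are wave analogues of the results of \cite{BGSS} for hard spheres. We also obtain the noise-free counterpart, for Rossby waves, of the convergence theorem in \cite{Fa}.

\begin{corollary}\label{cor}
Let $f,h\in C(\overline{\mathbb{D}})$ be real and even. Take centered Gaussian data as above, but with variances $N_*(k)(1+f(k)/L)$, and write $\E|\hat q_k(\tau/\eps^2)|^2=N_*(k)(1+f_L(\tau,k)/L)$. Then for every $\tau\ge0$,
\[
\lim_{\eps\to0}\limsup_{L\to\infty}\Big|\frac1{L^2}\sum_{k\in\mathbb{D}_L}h(k)f_L(\tau,k)-\la h,e^{-\tau\K}f\ra_{L^2}\Big|=0 .
\]
\end{corollary}

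The limits are taken in the same order as in \cite{LS}, and we obtain no rate. Low frequencies and zonal modes are not cut off. We do not remove the high frequency cutoff, and we do not derive the nonlinear equation \eqref{WKE} far from equilibrium.

\subsection{Outline of the approach}
We expand the Laplace transform $\phi$ of $X$ or $Y$ in Wiener chaos. The generator of the flow becomes $-i\cH+\eps(A-A^*)$, where $\cH$ is the free energy of a collection of waves, $A$ splits one wave into two, and $A^*$ merges two waves. This representation is familiar from stochastic dynamics \cite{LQSY,GP}, where dissipation controls the high chaos levels. Here there is no dissipation, and a direct use of unitarity loses a factor $\eps^{-1}$.

The first step recovers this factor. We prove that the exact solution satisfies
\be\label{apriori-intro}
\|A^*\phi_n\|\le C\eps\,n^3\|\phi\|
\ee
at every level $n$. The free flow has such a bound by Kato smoothing \cite{Ka}, because waves with different group velocities meet only briefly. For the nonlinear flow, the bound at level $n$ depends on the bound at level $n+1$. By varying the spectral parameter we make this dependence sublinear, and then the infinite system closes. Group velocities coincide only where the coupling vanishes, by the null structure of the $\beta$-plane equation used in \cite{PW}.

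The second step builds a modified observable $\psi$, by adding multilinear corrections of higher and higher degree. This resembles the construction of modified energies in \cite{CKSTT}. As in \cite{ESY}, the predicted damping is included in the denominators. The error terms describe recollisions, and we show that they vanish in the limit. The reason is geometric: along the resonant curve of a non-zonal wave, the group velocity does not stay on a straight line. The underlying compactness of connected terms is in the spirit of few-body scattering theory \cite{Fad}.

Finally, the correction of degree $n$ has size $O(n^{-c\lam})$, where $\lam$ is the Laplace variable. For large $\lam$ this beats the factor $n^3$ in \eqref{apriori-intro}. Large $\lam$ is enough to identify the limit at all times.

\subsection{Organization of the paper}
Section \ref{S2} sets up the chaos hierarchy and takes the large box limit. Section \ref{S3} contains the operator bounds and the proof of \eqref{apriori-intro}. Recollisions are ruled out in Section \ref{S4}, and the main results are proved in Section \ref{S5}. An elementary singular integral estimate is left to Appendix \ref{App}.

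\section{The chaos hierarchy}\label{S2}
\subsection{The generator}
In the variables $z_k$, equation \eqref{beta} is
\be\label{z}
\dot z_k=-i\om(k)z_k+\frac\eps{2L}\sum_{l+m=k}g(l,m)z_lz_m ,
\ee
and
\be\label{g}
g(l,m)=s_0(l,m)\,\frac{l\wedge m}{|l||m|}\ \frac{(l-m)\cdot(l+m)}{|l+m|},\qquad
s_0=\chi(l)\chi(m)\chi(l+m)\sqrt{\frac{\mu(l+m)}{\mu(l)\mu(m)}} .
\ee
We set $g=0$ when $l$, $m$ or $l+m$ vanishes. The function $g$ is bounded, symmetric and even. It satisfies $g_1+g_2+g_3=0$, because $\mu(k_1)(|k_2|^2-|k_3|^2)$ and its cyclic permutations add up to zero. Hence the divergence-free vector field \eqref{z} conserves $\sum|z_k|^2$. Its flow is global and preserves the Gibbs measure. Composition with the flow is a unitary group on $L^2$ of this measure, and polynomials lie in the domain of its generator.

Let $\p_k=\p/\p z_k$. Its adjoint is $\p_k^*=z_k-\p_{-k}$. Substitute $z_k=\p_k^*+\p_{-k}$ in the generator $\sum\dot z_k\p_k$, and use $g_1+g_2+g_3=0$. The terms with three derivatives cancel, and the generator becomes
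\be\label{gen}
-i\sum_k\om(k)\p_k^*\p_k+\eps(A_L-A_L^*),\qquad A_L=\frac1{2L}\sum_{l,m}g(l,m)\,\p_l^*\p_m^*\p_{l+m}.
\ee

\subsection{The large box limit}
Fix a total momentum $P$. Let $\F_n$ be the space of symmetric $L^2$ functions on
\[
\Gamma_n=\{(k_1,\dots,k_n)\in\mathbb{D}^n:\ k_1+\dots+k_n=P\},
\]
with the measure $dk_1\cdots dk_{n-1}$. We treat two cases together.
\begin{itemize}
\item \textbf{Case X:} $P=P_L=0$, $n_0=2$, $F(l,-l)=h(l)$ and $Z(\tau)=X(\tau,h)$. Here $h$ may be complex.
\item \textbf{Case Y:} $P=k$, $P_L=k_L$, $n_0=1$, $F=1$ and $Z(\tau)=Y(\tau,k)$.
\end{itemize}
Only levels $n\ge n_0$ occur. Let $\cH$ be multiplication by $\sum_i\om(k_i)-\om(P)$, with $\om(0)=0$. It vanishes on $\F_{n_0}$. Define $A:\F_n\to\F_{n+1}$ by
\be\label{A}
(A\psi)(k_1,\dots,k_{n+1})=\frac1{\sqrt{n+1}}\sum_{i<j}g(k_i,k_j)\,\psi\big(k_i+k_j,(k_l)_{l\ne i,j}\big).
\ee
We call $c=sg$, with $s\in C^\infty(\R^4)$, a \emph{coupling}, and we put
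\[
(B_c\Psi)(p,k_2,\dots,k_n)=\int c(l,p-l)\,\Psi(l,p-l,k_2,\dots,k_n)\,dl .
\]
On $\F_{n+1}$ we have $A^*=\frac12n\sqrt{n+1}\,\mathrm{Sym}\,B_g$, so $\|A^*\|\ls n^{3/2}$. On $\F_{n_0}$ we have $A^*=0$.

A \emph{test kernel} is a symmetric function in $C_c((\mathbb{D}\setminus\{0\})^n)$. To a kernel $\psi_n$ we associate the polynomial
\[
W^L(\psi_n)=\frac{L^{1-n}}{\sqrt{n!}}\sum_{k_1+\dots+k_n=P_L}\psi_n(k_1,\dots,k_n)\,\p_{k_1}^*\cdots\p_{k_n}^*1 .
\]
Its squared norm is the Riemann sum for $\|\psi_n\|^2$, and different levels are orthogonal. Moreover $Z(0)=W^L(F)$, and $A_L$ acts on kernels by \eqref{A}. For $\lam>0$ set
\[
\phi^L=\int_0^\infty e^{-\lam\tau}Z(\tau)\,d\tau,\qquad \T=\lam+i\eps^{-2}\cH-\eps^{-1}(A-A^*).
\]

\begin{lemma}\label{L:box}
Fix $\eps,\lam>0$. Every sequence $L\to\infty$ has a subsequence along which $\la W^L(\psi),\phi^L\ra\to\la\psi,\phi\ra$ for all finite sequences $\psi$ of test kernels. The limit $\phi=(\phi_n)_{n\ge n_0}\in\bigoplus\F_n$ satisfies
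\be\label{hier}
\T\phi=F\ \text{ at each level},\qquad \|\phi\|\le\|F\|/\lam,\qquad \lam\|\phi^L\|^2\to\Re\la F,\phi\ra .
\ee
\end{lemma}
\begin{proof}
Unitarity gives $\|\phi^L\|\le\|Z(0)\|/\lam$ and $\lam\|\phi^L\|^2=\Re\la Z(0),\phi^L\ra$. By translation invariance, the chaos kernels of $\phi^L$ have total momentum $P_L$. By \eqref{gen}, they solve the lattice version of $\T\phi=F$. Extend them to step functions and take weak limits. For a test kernel $\psi$, the lattice versions of $\cH\psi$, $A\psi$ and $A^*\psi$ converge boundedly and almost everywhere. Hence the equation passes to the limit.
\end{proof}

\section{Estimates on the interaction}\label{S3}
For $\Re\zeta>0$ let $R_\zeta=(\eps^2\zeta+i\cH)^{-1}$. In this section, implicit constants depend only on $\chi$, $\mu$ and the coupling $c$.

\subsection{Properties of $\om$ and $g$}
Identify $\R^2$ with $\mathbb{C}$. Then $\om(k)=-\Re(1/k)$, and the group velocity is $v(k)=\nabla\om(k)=\bar k^{-2}$. Put
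\[
w(l,m)=|v(l)-v(m)|=\frac{|l-m||l+m|}{|l|^2|m|^2},\qquad d(l,m)=\min\{|l|,|m|,|l-m|,|l+m|\}.
\]

\begin{lemma}\label{L:null}
For $l,m$ in a bounded set and any coupling $c$,
\[
|c|+d\,|\nabla c|\ls(dw)^{1/2},\qquad d\,\big(|\nabla v(l)|+|\nabla v(m)|\big)\ls w .
\]
\end{lemma}
\begin{proof}
Let $r=\max\{|l|,|m|\}$. Three of the four numbers $|l|,|m|,|l\pm m|$ are comparable to $r$, so their product is comparable to $r^3d$. Also $|l\wedge m|\le rd$. By \eqref{g},
\[
|c|+d|\nabla c|\ls \frac{rd\,|l-m|}{|l||m|}=\Big(r^2d^2\,\frac{|l-m|}{|l+m|}\,w\Big)^{1/2}\ls(dw)^{1/2}.
\]
For the second bound, $|\nabla v(l)|\sim|l|^{-3}$ and $w|l|^3\sim r^3d/|m|^3\ge d$. The same holds with $l$ and $m$ interchanged.
\end{proof}

\begin{lemma}\label{L:disp}
Let $I_c(p,t)=\int(cg\,e^{it\Omega})(l,p-l)\,dl$.
\begin{enumerate}
\item[(1)] The map $p\mapsto I_c(p,\cdot)\in L^1(\R)$ is continuous and compactly supported.
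\item[(2)] For any disc $S$ of radius $\rho\le1$, the image of $\one_S(l)g(l,p-l)^2dl$ under $l\mapsto\Omega(l,p-l)$ has density $\ls|p|\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $p\ne0$, and put $m=p-l$ and $d_0=\min\{|l|,|m|,|l-m|\}$. We have $l\wedge m=l\wedge p$ and $|l\wedge m|\le|p|d_0$. Also $\nabla_l\Omega$ is the complex conjugate of $p(l-m)/(l^2m^2)$. Hence
\[
|\p_l^\alpha c|\ls G\,d_0^{-|\alpha|},\qquad |\p_l^\alpha\nabla_l\Omega|\ls w\,d_0^{-|\alpha|},\qquad
G:=\frac{|p|\,d_0\,|l-m|}{|l||m|},\qquad \frac{G^2}{w}\ls|p|d_0^2 .
\]
Use a partition of unity on discs whose radius $\varrho$ is a small multiple of $d_0$. There are $O(1)$ discs at each dyadic scale. After two integrations by parts, one disc contributes $O(\varrho^2G^2(1+\varrho w|t|)^{-2})$ to $I_c$. This has $L^1$ norm $O(|p|\varrho^3)$.

Summation gives $\|I_c(p,\cdot)\|_{L^1}\ls|p|$, and so continuity at $p=0$. The small scales contribute a uniformly small amount, so continuity at $p\neq0$ follows by dominated convergence.

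On each disc the level sets of $\Omega$ are Lipschitz graphs. By the coarea formula, the disc contributes $O(\min\{\varrho,\rho\}\,|p|\varrho^2)$ to the density in (2). Summation gives (2).
\end{proof}

Define $\sigma_c(p,z)=\int_0^\infty e^{-zt}I_c(p,t)\,dt$ for $\Re z\ge0$. By part (1), $\sigma_c$ is bounded, and $\sigma_c(p,z)\to\sigma_c(p,0)$ uniformly in $p$ as $z\to0$. In particular $\gamma=\frac12\sigma_g(\cdot,0)$ is continuous with compact support.

Part (2) and the Cauchy--Schwarz inequality give
\be\label{kato1}
\eps\|B_cR_\zeta\|\ls(\Re\zeta)^{-1/2},\qquad \|B_c\one_{|\cH|\le M\eps^2}\|\ls\eps M^{1/2}.
\ee
For fixed values of its arguments, $B_ce^{-it\cH}\Psi$ is, up to a phase, the Fourier transform of the image of $c\Psi\,dl$ under $\Omega$. So part (2) and Plancherel's theorem give $\int_\R\|B_ce^{-it\cH}\Psi\|^2dt\ls\|\Psi\|^2$. Applying Plancherel's theorem again,
\be\label{kato2}
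\eps^2\int_\R\|B_cR_{\lam+is}\Psi\|^2\,ds\ls\|\Psi\|^2\qquad\text{for all }\lam>0 .
\ee
Finally, \eqref{kato1} implies, with $A$ acting on $\F_n$,
\be\label{kato3}
\eps\|A^*R_\zeta\|+\eps\|R_\zeta A\|\ls n^{3/2}(\Re\zeta)^{-1/2}.
\ee

\subsection{Splitting followed by merging}\label{S3.2}
Let $\psi\in\F_n$. By \eqref{A}, the function $\sqrt{n+1}\,B_cR_\zeta A\psi$ is a sum over the pairs $\{i,j\}$ created by $A$. The operator $B_c$ merges the pair $\{1,2\}$. There are three kinds of terms.

\textbf{Case 1: The diagonal term, $\{i,j\}=\{1,2\}$.} It equals $\sigma_c(p,\eps^2\zeta+i\cH)\psi$, and has norm $\ls\|\psi\|$.

\textbf{Case 2: The $\binom{n-1}2$ disconnected terms, $\{i,j\}\cap\{1,2\}=\emptyset$.} If a wave $p'$ splits into $x$ and $p'-x$, the term is
\[
g(x,p'-x)\,B_c\big(\eps^2\zeta+i\cH-i\Omega(x,p'-x)\big)^{-1}\psi .
\]
Integrate its square in $x$ using Lemma \ref{L:disp}(2). Its squared norm is at most a constant times
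\be\label{disc}
\eps^2\int_\R\|B_cR_{\Re\zeta+is}\psi\|^2ds ,
\ee
which is $\ls\|\psi\|^2$ by \eqref{kato2}.

\textbf{Case 3: The $2(n-1)$ exchange terms.} Two waves $p$ and $y$ enter. The wave $p$ splits into $x$ and $r$, and $r$ merges with $y$. Fix $Q=p+y$ and the other $n-2$ momenta. The term is then an integral operator from $L^2(dy)$ to $L^2(dx)$ with kernel
\be\label{ex}
J(x,y)=\frac{c(r,y)\,g(x,r)}{\eps^2\Re\zeta+iE(x,y)},\qquad p=Q-y,\quad r=Q-x-y .
\ee
The two arguments of $c$ may be interchanged, which makes no difference below. Here
\[
E=H(y)-\Omega(x,r)+\eps^2\Im\zeta,\qquad H(y)=\om(y)+\om(Q-y)-E_0 .
\]
The constant $E_0$ depends on the other momenta, and $H(y)$ is the value of $\cH$ on the incoming configuration. Note that
\be\label{grads}
\nabla_xE=v(x)-v(r),\qquad\nabla_yE=v(y)-v(r),\qquad\nabla H=v(y)-v(p).
\ee
Put $\delta_Q(x,y)=\min\{d(x,r),d(r,y)\}$.

\begin{lemma}\label{L:ex}
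The operator \eqref{ex} is bounded uniformly in $Q,E_0,\eps,\zeta$. If its kernel is multiplied by a smooth cutoff to the region $\delta_Q\le2\delta_0$, with gradient $O(1/\delta_0)$, then its norm is $\ls\delta_0^{1/2}$.
\end{lemma}
\begin{proof}
The function $\delta_Q$ is comparable to the distance from a union of seven affine planes in $\R^4$. Take a Whitney partition of unity, with dyadic cubes whose side $\rho$ is a small multiple of $\delta_Q$. Only $O(\rho^{-2})$ cubes of side $\rho$ meet the support of $J$.

By \eqref{grads} and the second bound of Lemma \ref{L:null}, Lemma \ref{L:sing} applies on each cube. The two gradients have sizes $w(x,r)$ and $w(r,y)$. By the first bound of Lemma \ref{L:null}, the corresponding piece has norm $\ls\rho\,(d(x,r)d(r,y))^{1/2}\ls\rho^{3/2}$.

The norm of a block matrix is at most the $\ell^2$ sum of the norms of its blocks. So the cubes of side $\rho$ together contribute $O(\rho^{1/2})$. Summing over dyadic $\rho$ proves both claims.
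\end{proof}

Adding the three cases, we obtain on $\F_n$, uniformly in $\eps$ and $\zeta$,
\be\label{ARA}
\|B_cR_\zeta A\|\ls n^{3/2},\qquad\|A^*R_\zeta A\|\ls n^3 .
\ee

\subsection{Key a priori estimate}
\begin{proposition}\label{P:apriori}
If $\phi\in\bigoplus\F_n$ solves $\T\phi=F$, then $\|A^*\phi_n\|\le C\eps n^3\|\phi\|$ for all $n>n_0$. The constant $C$ is independent of $\eps$, $\lam$ and $n$.
\end{proposition}
\begin{proof}
We may assume $\phi\neq0$. Let $x_n=\|A^*\phi_n\|/(\eps\|\phi\|)$. For $n>n_0$ and any $\nu\ge0$, the equation at level $n$ can be written as
\[
\phi_n=R_{\lam+\nu}\big(\eps^2\nu\phi_n+\eps A\phi_{n-1}-\eps A^*\phi_{n+1}\big).
\]
Apply $A^*$, and use \eqref{kato3} and \eqref{ARA}:
\[
x_n\le C_0n^{3/2}(\lam+\nu)^{-1/2}(\nu+x_{n+1})+C_0n^3 .
\]
The choice $\nu=x_{n+1}$ gives $x_n\le2C_0n^{3/2}x_{n+1}^{1/2}+C_0n^3$. The crude bound $x_n\ls\eps^{-1}n^{3/2}$ shows that $M=\sup_{n>n_0}n^{-3}x_n$ is finite. Therefore $M\le4C_0M^{1/2}+C_0$, which bounds $M$ in terms of $C_0$.
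\end{proof}

\section{Absence of recollisions}\label{S4}
From now on, limits are taken as $\eps\to0$ unless stated otherwise. Implicit constants may depend on $n$, $\zeta$ and $\lam$.

\subsection{Geometry of the resonant curves}
A wave vector $p$ is \emph{zonal} if $p^{(1)}=0$.

\begin{lemma}\label{L:geom}
Let $p\ne0$ and $\mathcal C_p=\{r\ne0,p:\ \Omega(p-r,r)=0\}$.
\begin{enumerate}
\item[(1)] If $p$ is zonal, then $g(p-r,r)=0$ on $\mathcal C_p$.
\item[(2)] If $p$ is not zonal and $\ell$ is a straight line, then $\{r\in\mathcal C_p:v(r)\in\ell\}$ is finite.
\end{enumerate}
\end{lemma}
\begin{proof}
For zonal $p$, the resonance condition is $r^{(1)}(|r|^{-2}-|p-r|^{-2})=0$. So $r$ and $p-r$ are parallel or have equal length, and (1) follows from \eqref{g}.

For (2), put $u=1/r$ and $s=1/p$, so that $\Re s\ne0$. The resonance condition becomes
\[
\Phi(u):=\Re\Big(u+\frac{s^2}{u-s}\Big)=0 .
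\]
The condition $v(r)\in\ell$ becomes $\Re(\alpha u^2)=\beta$, with $\alpha\ne0$ and $\beta\in\R$. This set is a rectangular hyperbola, or a pair of lines through $0$.

Suppose the intersection is infinite. Being semi-algebraic, it contains an arc. The polynomial $|u-s|^2\Phi(u)$ then vanishes on a whole branch of the hyperbola, or on a whole line through $0$. Consequently $\Re u\to0$ at both ends of that curve. This is impossible for a branch, whose asymptotes are perpendicular. It is impossible for a line through $0$ because $\Phi(0)=-\Re s\ne0$.
\end{proof}

We use two standard facts about semi-algebraic sets \cite{BCR,YC}.
\begin{itemize}
\item If a projection of the set has dimension at most $m$, and its fibers have dimension at most $m'$, then the set has dimension at most $m+m'$.
\item A bounded set of dimension $m$ meets $O(\rho^{-m})$ cubes of a grid of side $\rho$.
\end{itemize}

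\begin{lemma}\label{L:small}
For fixed $\zeta$, $M$ and $\rho_0>0$, the norm of the operator with kernel $J(x,y)\one_{|H(y)|\le M\eps^2}$ tends to zero, uniformly in $|Q|\ge\rho_0$ and $E_0\in\R$.
\end{lemma}
\begin{proof}
By Lemma \ref{L:ex}, we may insert a smooth cutoff to $\delta_Q\ge\delta_0$, with $\delta_0>0$ fixed. The kernel then vanishes unless $Q$ and $E_0$ lie in a bounded set. So it suffices to consider a sequence $\eps\to0$ along which they converge.

Denote the limits by $Q\ne0$ and $E_0$, and let $H$ and $E=H-\Omega$ be the limiting functions. The kernels are supported in the compact set $\mathcal S=\{|x|,|y|\le1,\ \delta_Q\ge\delta_0/2\}$. There $H$ and $E$ are smooth, and $\nabla_xE$ and $\nabla_yE$ do not vanish. Define
\[
\mathcal Z=\{(x,y)\in\mathcal S:\ H=E=0,\ \ \nabla H\wedge\nabla_yE=0\}.
\]
Since $Q\neq0$, the gradient $\nabla H$ vanishes only at $y=Q/2$. Thus $\{H=0\}$ has dimension at most one, as does each $\mathcal C_p$. Hence $\dim\mathcal Z\le2$.

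Split $\mathcal Z=\mathcal Z_1\cup\mathcal Z_2$, where $p=Q-y$ is non-zonal on $\mathcal Z_1$ and zonal on $\mathcal Z_2$. If $(x,y)\in\mathcal Z_1$ and $y\ne Q/2$, then $r\in\mathcal C_p$. By \eqref{grads}, $v(r)$ also lies on the line through the distinct points $v(y)$ and $v(p)$. Lemma \ref{L:geom}(2) leaves finitely many $x$ for each such $y$, so $\dim\mathcal Z_1\le1$. By Lemma \ref{L:geom}(1), the numerator of $J$ vanishes on $\mathcal Z_2$.

Take a smooth partition of unity on a grid of small side $\rho$, and apply Lemma \ref{L:sing} to the pieces that meet $\mathcal Z$. The indicator depends only on $y$, so it can be discarded for these pieces.
\begin{itemize}
\item There are $O(\rho^{-1})$ pieces meeting $\mathcal Z_1$, each of norm $O(\rho)$.
\item There are $O(\rho^{-2})$ pieces meeting $\mathcal Z_2$, each of norm $O(\rho^2)+o(1)$.
\end{itemize}
Their sum has norm $O(\rho^{1/2})+o(1)$.

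The rest of the kernel is supported in a fixed compact set disjoint from $\mathcal Z$. Cover this set by finitely many neighborhoods of the following three types.
\begin{itemize}
\item \textbf{Case 1:} $H\ne0$. The indicator vanishes for small $\eps$.
\item \textbf{Case 2:} $E\ne0$. The kernel is bounded, and the measure of its support tends to zero because $\{H=0\}$ is a null set.
\item \textbf{Case 3:} $y\mapsto(H,E)$ is a coordinate system. The absolute value of the kernel has integral $O(\eps^2|\log\eps|)$ in $y$. It has integral $O(|\log\eps|)$ in $x$, since $\nabla_xE\ne0$.
\end{itemize}
By Schur's test, the norm tends to zero in each case. Now let $\rho\to0$.
\end{proof}

\subsection{Outgoing families}
\begin{definition}
Let $n>n_0$. A bounded family $\psi=\psi^\eps\in\F_n$ is \emph{outgoing} if
\begin{itemize}
\item[(O1)] $\lim_{M\to\infty}\limsup_{\eps\to0}\|\one_{|\cH|>M\eps^2}\psi\|=0$;
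\item[(O2)] $\lim_{\rho\to0}\limsup_{\eps\to0}\|\one_{|k_1+k_2|<\rho}\psi\|=0$;
\item[(O3)] $\eps\|B_cR_\zeta\psi\|\to0$ for every coupling $c$ and every $\zeta$ with $\Re\zeta>0$.
\end{itemize}
\end{definition}

Condition (O3) expresses that no two waves meet in the future under the free flow. For $n>n_0$, let $\G$ be multiplication by $\sum_i\gamma(k_i)$ on $\F_n$. On $\F_{n_0}$, let $\G=\K$ in Case X and $\G=\gamma(P)$ in Case Y.

\begin{proposition}\label{P:norec}
Let $\psi$ be an outgoing family, or a fixed element of $\F_{n_0}$. For every coupling $c$ and all $\zeta,\zeta'$ with positive real part,
\be\label{norec}
B_c(R_\zeta-R_{\zeta'})A\psi\to0,\qquad (A^*R_\zeta A-\G)\psi\to0 .
\ee
\end{proposition}
\begin{proof}
Suppose first that $\psi$ is outgoing, and consider the three kinds of terms in Section \ref{S3.2}. By (O1), the diagonal term is $\sigma_c(p,0)\psi+o(1)$. The exchange terms tend to zero by (O1), (O2) and Lemmas \ref{L:ex} and \ref{L:small}.

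For the disconnected terms we show that \eqref{disc} tends to zero. On a bounded range of $s$, this follows from (O3), \eqref{kato1} and dominated convergence. For $|s|\ge S\ge2M$, split $\psi$ at $|\cH|=M\eps^2$. By \eqref{kato1} and \eqref{kato2}, that range contributes
\[
O(M/S)+O\big(\|\one_{|\cH|>M\eps^2}\psi\|^2\big).
\]
Let $S\to\infty$ and then $M\to\infty$.

Thus $\sqrt{n+1}\,B_cR_\zeta A\psi=\sigma_c(p,0)\psi+o(1)$, and the main term does not depend on $\zeta$. Taking $c=g$ and symmetrizing gives $A^*R_\zeta A\psi=\G\psi+o(1)$.

Now let $\psi\in\F_{n_0}$. In Case Y only the diagonal term is present, and the same conclusion holds. In Case X there are also two exchange terms, with $Q=E_0=0$. By Lemma \ref{L:ex} we may assume that $\psi$ is smooth, and cut the kernel off to $\delta_Q\ge\delta_0$. An exchange term then has the form
\[
\int_0^\infty e^{-\eps^2\zeta t}\int b(x,y)\,e^{it\Omega(x,r)}\,dy\,dt ,
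\]
with $b$ smooth and compactly supported. The phase has no critical point in $y$, so the inner integral is $O((1+t)^{-2})$. Hence the term converges uniformly to a limit independent of $\zeta$.

It remains to identify the limit of $A^*R_\zeta A$ on $\F_2$. For even $f,h$, formula \eqref{A} gives $Ah=3^{-1/2}\sum_jg_jh_j$. For real $\zeta$, the symmetry $k\mapsto-k$ yields
\[
\la f,A^*R_\zeta Ah\ra=\frac13\int_{\Gamma_3}\frac{\eps^2\zeta}{\eps^4\zeta^2+\cH^2}\ \overline{\textstyle\sum_jg_jf_j}\ {\textstyle\sum_jg_jh_j}.
\]
So the limit is the operator $\K$ of \eqref{K}, and it is bounded, self-adjoint and nonnegative.
\end{proof}

\begin{lemma}\label{L:closure}
Let $\lam>0$.
\begin{enumerate}
\item[(1)] The outgoing families in $\F_n$ form a linear space. It is closed under limits that are uniform in $\eps$, and it is stable under $\eps^2R_\lam$ and under $\G$.
\item[(2)] If $\psi$ is as in Proposition \ref{P:norec}, then $\eps R_\lam A\psi$ is outgoing.
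\end{enumerate}
\end{lemma}
\begin{proof}
We use the resolvent identity $\eps^2R_\zeta R_\lam=(R_\zeta-R_\lam)/(\lam-\zeta)$. By this identity and \eqref{kato1}, $\eps B_cR_\zeta$ is locally Lipschitz in $\zeta$, uniformly in $\eps$. So it is enough to check (O3) for $\zeta\ne\lam$.

(1) Closedness follows from \eqref{kato1}. Bounded multiplication operators preserve (O1) and (O2). The resolvent identity shows that $\eps^2R_\lam$ preserves (O3). For $\G$, approximate $\gamma$ uniformly by a smooth function $\tilde\gamma$, with corresponding operator $\tilde\G$. Then
\[
B_cR_\zeta\tilde\G=B_{\tilde c}R_\zeta+\Big(\sum_{i\ge2}\tilde\gamma(k_i)\Big)B_cR_\zeta,\qquad \tilde c=(\tilde\gamma(l)+\tilde\gamma(m))\,c ,
\]
and $\tilde c$ is again a coupling.

(2) The family is bounded by \eqref{kato3}. Property (O3) follows from the resolvent identity and the first limit in \eqref{norec}. Where $|\cH|>M\eps^2$ we have $|R_\lam|\le2|R_M|$, so (O1) follows from \eqref{kato3}.

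For (O2), consider the term $\{i,j\}$ of \eqref{A} on the set $|k_1+k_2|<\rho$. If $\{i,j\}=\{1,2\}$, the splitting wave has $|p|<\rho$. If $\{i,j\}$ and $\{1,2\}$ share one index, then one of the new waves is confined to a disc of radius $\rho$. In both cases Lemma \ref{L:disp}(2) bounds the norm by $O(\rho^{1/2})$. If the pairs are disjoint, then $\psi$ has level $n\ge3>n_0$, and we use (O2) for $\psi$.
\end{proof}

\section{The kinetic limit}\label{S5}
\subsection{The modified observable}
Let $\gamma_*=1+\sup\Re\gamma$, and fix $\lam>6\gamma_*$. Define
\be\label{psi}
\psi_{n_0}=(\lam+\G)^{-1}F,\qquad \psi_{n+1}=\eps\big(\eps^2(\lam+\G)+i\cH\big)^{-1}A\psi_n .
\ee

\begin{lemma}\label{L:psi}
For every $n\ge n_0$, the family $\psi_{n+1}$ is outgoing, and
\be\label{en}
e_n:=\eps^{-1}A^*\psi_{n+1}-\G\psi_n\to0 .
\ee
Moreover, $\limsup_{\eps\to0}\|\psi_n\|\le Cn^{-\lam/(2\gamma_*)}$ with $C$ independent of $n$.
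\end{lemma}
\begin{proof}
On $\F_{n+1}$, the operator $\G$ is a bounded multiplier with nonnegative real part. So $\|\kappa-\G\|<\kappa+\lam$ for large $\kappa$. The series
\[
\psi_{n+1}=\sum_{j\ge0}\big[\eps^2R_{\lam+\kappa}(\kappa-\G)\big]^j\,\eps R_{\lam+\kappa}A\psi_n
\]
then converges uniformly in $\eps$. By Lemma \ref{L:closure} and induction, $\psi_{n+1}$ is outgoing.

Next, $\psi_{n+1}=\eps R_\lam A\psi_n-\eps^2R_\lam\G\psi_{n+1}$, and therefore
\[
e_n=(A^*R_\lam A-\G)\psi_n-\eps A^*R_\lam\G\psi_{n+1}.
\]
The first term tends to zero by Proposition \ref{P:norec}. The second tends to zero by (O3) for $\G\psi_{n+1}$.

Put $j_n=\Re\la\psi_n,\G\psi_n\ra\ge0$. By \eqref{psi} and \eqref{en},
\[
\lam\|\psi_{n+1}\|^2+j_{n+1}=\eps^{-1}\Re\la A^*\psi_{n+1},\psi_n\ra=j_n+o(1).
\]
Since $j_{n+1}\le\gamma_*(n+1)\|\psi_{n+1}\|^2$, we get
\[
\Big(1+\frac{\lam}{\gamma_*(n+1)}\Big)\limsup j_{n+1}\le\limsup j_n .
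\]
Hence $\limsup j_n\le Cn^{-\lam/\gamma_*}$. The last claim follows from $\lam\|\psi_{n+1}\|^2\le j_n+o(1)$.
\end{proof}

\begin{proposition}\label{P:approx}
Let $\lam>6\gamma_*$ and $\delta>0$. For every sufficiently small $\eps$ there is a finite sequence $\psi^\sharp$ of test kernels such that
\[
\limsup_{L\to\infty}\|\phi^L-W^L(\psi^\sharp)\|\le\delta,\qquad\|\psi^\sharp_{n_0}-(\lam+\G)^{-1}F\|\le\delta .
\]
\end{proposition}
\begin{proof}
For $K>n_0$, let $\psi=\sum_{n_0\le n\le K}\psi_n$. By \eqref{psi},
\be\label{res}
\T\psi-F=\sum_{n_0\le n<K}e_n-\G\psi_K-\eps^{-1}A\psi_K .
\ee
Take any subsequence and limit $\phi$ as in Lemma \ref{L:box}, and set
\[
\Theta=\lim_L\|\phi^L\|^2-2\Re\la\phi,\psi\ra+\|\psi\|^2 .
\]
The operator $\T-\lam$ is skew-symmetric and $\psi$ has finitely many levels. Thus
\[
2\lam\la\phi,\psi\ra=\la F,\psi\ra+\la\phi,\T\psi\ra,\qquad\lam\|\psi\|^2=\Re\la\psi,\T\psi\ra .
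\]
Together with \eqref{hier}, these identities give
\[
\lam\Theta=\Re\la\psi-\phi,\T\psi-F\ra .
\]
Now insert \eqref{res}. Its last term lies in $\F_{K+1}$, so it is orthogonal to $\psi$. By Proposition \ref{P:apriori},
\[
\eps^{-1}|\la\phi,A\psi_K\ra|=\eps^{-1}|\la A^*\phi_{K+1},\psi_K\ra|\le CK^3\|\phi\|\|\psi_K\| .
\]
Also $\|\G\psi_K\|\le CK\|\psi_K\|$. Lemma \ref{L:psi} therefore gives
\[
\Theta\le CK^{3-\lam/(2\gamma_*)}+o(1)\qquad\text{as }\eps\to0 ,
\]
with $C$ independent of $K$, and uniformly over the subsequences. The exponent is negative. Choose $K$ large and then $\eps$ small, so that $\Theta\le\delta^2/2$.

Finally, let $\psi^\sharp$ be a finite sequence of test kernels close to $\psi$ in norm. Along each subsequence,
\[
\lim_L\|\phi^L-W^L(\psi^\sharp)\|^2=\lim_L\|\phi^L\|^2-2\Re\la\phi,\psi^\sharp\ra+\|\psi^\sharp\|^2 .
\]
This is at most $\delta^2$ once $\psi^\sharp$ is close enough to $\psi$.
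\end{proof}

\subsection{Proof of the main theorems}
\begin{proof}[Proof of Theorem \ref{thm1}]
By polarization over complex $h$, it suffices to compare
\[
C_{\eps,L}(\tau)=\E[\overline{Z(0)}Z(\tau)]\qquad\text{with}\qquad C(\tau)=\la F,e^{-\tau\G}F\ra .
\]
The Laplace transform of $C_{\eps,L}$ is $\la W^L(F),\phi^L\ra$. By Proposition \ref{P:approx}, for every $\lam>6\gamma_*$,
\be\label{lap}
\lim_{\eps\to0}\limsup_{L\to\infty}\Big|\int_0^\infty e^{-\lam\tau}\big(C_{\eps,L}(\tau)-C(\tau)\big)\,d\tau\Big|=0 .
\ee

Suppose the theorem fails. A diagonal argument gives $\eps_j\to0$ and $L_j\to\infty$ with two properties. The Laplace transforms converge for all rational $\lam>6\gamma_*$, but $\sup_{[0,\tau_*]}|C_{\eps_j,L_j}-C|$ stays bounded away from zero.

By the spectral theorem, $C_{\eps_j,L_j}(\tau)=\int e^{i\tau s}m_j(ds)$ with positive measures $m_j$ whose masses tend to $\|F\|^2$. Let $m$ be a vague limit point. Then $\int(\lam-is)^{-1}m(ds)$ equals the Laplace transform of $C$ at all those $\lam$. By uniqueness of the Laplace transform, $\int e^{i\tau s}m(ds)=C(\tau)$ for all $\tau\ge0$.

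In particular $m$ has mass $\|F\|^2$, so the convergence to $m$ is weak. The Fourier transforms therefore converge locally uniformly along a subsequence. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We use the following theorem of \cite{NP,PT}. Consider a vector of real multiple Wiener--It\^o integrals of fixed orders, with convergent covariances. Suppose that for each kernel, of order $n$, the self-contractions of orders $1,\dots,n-1$ tend to zero. Then the vector converges in law to a Gaussian vector.

Let $\psi_n$ be a test kernel and $1\le r<n$. View the coefficient tensor of $W^L(\psi_n)$ as a matrix from $r$ variables to the other $n-r$. The total momentum is fixed, so this matrix is block diagonal with respect to the sum of the first $r$ momenta. Each block has $O(L^{2(n-2)})$ entries of size $O(L^{1-n})$. Hence the matrix has operator norm $O(1/L)$ and Hilbert--Schmidt norm $O(1)$.

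The same bounds hold for the real and imaginary parts of $W^L(\psi_n)$, so their contractions are $O(1/L)$. Therefore any fixed real linear combination $S^\sharp$ of such real and imaginary parts satisfies
\be\label{clt}
\E e^{iS^\sharp}-e^{-\E(S^\sharp)^2/2}\to0\qquad\text{as }L\to\infty .
\ee

Fix $\delta>0$. By Theorem \ref{thm1} and stationarity, there is $\theta>0$ such that $\|Z(\tau')-Z(\tau)\|\le\delta$ for $|\tau'-\tau|\le\theta$, provided $\eps$ is small and then $L$ is large. The function $\theta^{-1}\one_{[\tau,\tau+\theta]}$ can be approximated in $L^1(0,\infty)$ by finite linear combinations of $e^{-\lam s}$ with $\lam>6\gamma_*$, by the Weierstrass theorem. So $Z(\tau)$ is within $O(\delta)$ in $L^2$ of a fixed finite linear combination of the variables $\phi^L$.

Apply this to every variable in $S$, and then use Proposition \ref{P:approx}. For small $\eps$ we find $S^\sharp$ as in \eqref{clt} with $\limsup_L\|S-S^\sharp\|\le C\delta$. Since $\delta$ is arbitrary, the theorem follows.
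\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The density of the initial law with respect to the Gibbs measure is
\[
\varrho_L=\exp\Big\{\frac12\sum_{k\in\mathbb{D}_L}\Big(\frac{f(k)\,|z_k|^2}{L+f(k)}-\log\Big(1+\frac{f(k)}L\Big)\Big)\Big\}.
\]
A direct Gaussian integration shows that $\varrho_L$ is bounded in $L^4$ for large $L$. By Taylor's formula,
\[
\log\varrho_L=2^{-1/2}X(0,f)-\tfrac14\|f\|^2+o(1)
\]
in probability. Moreover,
\[
L^{-2}\sum_kh(k)f_L(\tau,k)=\sqrt2\,\E[\varrho_LX(\tau,h)].
\]
By Theorems \ref{thm1} and \ref{thm2}, the pair $(X(0,f),X(\tau,h))$ converges in law to a centered Gaussian pair $(\xi,\xi')$, with $\E\xi^2=\|f\|^2$ and $\E\xi\xi'=\la f,e^{-\tau\K}h\ra$. By uniform integrability, the last display converges to
\[
\sqrt2\,\E\big[e^{\xi/\sqrt2-\|f\|^2/4}\,\xi'\big]=\E\xi\xi'=\la h,e^{-\tau\K}f\ra .\qedhere
\]
\end{proof}

\appendix
\section{A singular integral estimate}\label{App}
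\begin{lemma}\label{L:sing}
Let $S,S'\subset\R^2$ be discs of radius $\rho$, and let $E$ be a real $C^2$ function on the product of the concentric discs of radius $4\rho$. Suppose that there are nonzero vectors $e,e'$ with
\[
|\nabla_xE-e|\le\frac{|e|}{10},\quad|\nabla_yE-e'|\le\frac{|e'|}{10},\quad\rho|\nabla_x^2E|\le|e|,\quad\rho|\nabla_y^2E|\le|e'| .
\]
Then for $b\in C_c^1(S\times S')$ and $\eta>0$, the kernel $b/(\eta+iE)$ defines an operator on $L^2(\R^2)$ of norm at most
\[
C\rho\,(|e||e'|)^{-1/2}\big(\|b\|_\infty+\rho\|\nabla b\|_\infty\big),
\]
where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
By scaling and by the symmetry between $x$ and $y$, we may assume $\rho=1$, $\|b\|_{C^1}\le1$ and $|e|=1\ge|e'|=\beta$. Center the discs at $0$, and rotate each variable so that $e$ and $e'$ point along the first axis. Freeze the second coordinates of $x$ and $y$, which range over $[-1,1]$. It then suffices to bound the kernel in one variable on $[-1,1]^2$. The function $E$ is defined on $[-2,2]^2$, with $\p_xE\in[0.9,1.1]$ and $\p_yE\sim\beta$.

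The set of $y\in[-1,1]$ for which $E(\cdot,y)$ has a zero $\xi(y)\in[-2,2]$ is an interval, and $|\xi'|\sim\beta$ there. For the other $y$, we have $|E|\ge0.9$ when $|x|\le1$, so the kernel is bounded.

On the interval, put $s=x-\xi(y)$ and $m(y)=\p_xE(\xi(y),y)$. Then $E=m(y)s+O(s^2)$ and $|E|\sim|s|$. Hence
\[
\frac{b(x,y)}{\eta+iE(x,y)}=\frac{b(\xi(y),y)}{m(y)}\,\frac1{\eta+is}+O\Big(1+\frac{\eta}{\eta^2+s^2}\Big).
\]
Convolution with $(\eta+is)^{-1}$ has a Fourier multiplier bounded by $2\pi$, and $\eta/(\eta^2+s^2)$ has integral $\pi$. The change of variable $y\mapsto\xi(y)$ costs a factor $\beta^{-1/2}$. This proves the lemma.
\end{proof}

\end{document}
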